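\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{openproblems}[theorem]{Open Problems}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hh}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}

\title{On the genericity of loxodromic elements\\ in groups of $2\times2$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated subgroup of $\SL_2$ over any field, and suppose that $\Gamma$ is not virtually solvable. For every finite generating set, we prove that the uniform measure on the ball of radius~$n$ in the Cayley graph has exponentially small norm in the regular representation. It follows that a proper subvariety contains an exponentially small proportion of the ball. It also follows that, up to an exponentially small proportion, every element of the ball acts loxodromically on one of finitely many trees or hyperbolic $3$-spaces. We assume neither an automatic structure nor a WPD element. The result covers Hilbert modular groups and the groups $\SL_2(\Z[1/N])$, which include irreducible lattices of arbitrarily large rank.
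\end{abstract}

\section{Introduction}

In a group with some negative curvature, a typical element is expected to be loxodromic. This is well understood when the element is produced by a random walk. It is much harder when the element is drawn uniformly from a large ball in a Cayley graph, because this distribution has no independent increments and little is known about geodesics.

Wiest~\cite{Wiest} showed that a positive proportion of elements is loxodromic when the group has a suitable regular normal form which projects to quasi-geodesics in a hyperbolic space. He asked whether the proportion tends to~$1$, and whether translation lengths grow linearly. Genericity was proved for braid groups with Garside's generators in~\cite{CarusoWiest}, and for hyperbolic groups in~\cite{GTT}. Choi then treated all generating sets of mapping class groups~\cite{Choi1} and of acylindrically hyperbolic groups~\cite{Choi2}. Recently Ding and Yang~\cite{DY} obtained exponential genericity and linear translation length for all generating sets, for non-elementary actions with a WPD element.

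Some of the most classical groups acting on hyperbolic spaces are out of reach of these results. The group $\SL_2(\Z[\sqrt2])$ acts on the hyperbolic plane, and $\SL_2(\Z[1/p])$ acts on a tree, but neither is acylindrically hyperbolic. Random walks on such groups are known to avoid subvarieties~\cite{Aoun,BB}. For their balls, with an arbitrary generating set, we know of no published proof that even the triangular matrices have density zero.

In this paper we treat all groups of $2\times2$ matrices. An informal version of the result follows; the precise one is Theorem~\ref{T:main}.
\smallskip

{\bf Theorem} \ {\sl Let $\Gamma$ be a finitely generated subgroup of $\SL_2$ over any field, not virtually solvable, with any finite generating set. Then the spectral radius of the ball of radius~$n$ decays exponentially. All but an exponentially small proportion of this ball lies outside a given proper subvariety, and acts loxodromically on one of finitely many hyperbolic spaces. If the entries are algebraic numbers, the translation length is at least linear in~$n$.}
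\smallskip

The first assertion answers, for these groups, a question of Juschenko and Nagnibeda \cite[Question 6(3)]{JN}. They asked whether the spectral radius of the balls of a non-amenable group tends to zero, and noted that property~RD is sufficient. Groups such as $\SL_2(\Z[1/p])$ do not have this property.

Section~\ref{S:examples} contains examples and applications. We first discuss arithmetic groups. We then show that the hyperbolic space cannot be prescribed in advance. Next we prove that a generic pair of elements generates a Zariski dense subgroup. Finally we obtain a pointwise ergodic theorem for balls.

The proof starts from a familiar principle: a family of elements with full growth, glued to itself along short connecting words, should produce too many elements. Versions of it appear in \cite{DOP,Yang,Choi1,DY}, and multiplying by one of finitely many elements in order to avoid cancellation goes back to~\cite{AMS}. In those counting arguments a product essentially determines its factors. Here it does not, because a diagonal matrix can slide through the joint between two triangular matrices. The main new point is the construction of connecting words which prevent this sliding and cost almost nothing in the count. Over global fields it uses a sieve and the divisor bound, and over other fields it uses specialization.

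\section{Statement of the main result}

Throughout, $\F$ is a field and $\Gamma$ is a finitely generated subgroup of $\SL_2(\F)$ which is not virtually solvable. We fix a finite symmetric generating set.

\begin{notation}
We write $|g|$ for the word length, $B(n)$ for the ball of radius~$n$ centered at the identity, and $\mu_n$ for the uniform probability measure on~$B(n)$. The growth exponent is $h=\lim\frac1n\log\#B(n)$. It is positive by the Tits alternative, and $\#B(n)\geqslant e^{hn}$ by submultiplicativity.

Let $\lambda$ be the left regular representation of~$\Gamma$. For a finite set $A\subset\Gamma$ we put
$$\Lambda(A)=\Big\|\sum_{g\in A}\lambda(g)\Big\|,\qquad\text{and}\qquad \rho(n)=\frac{\Lambda(B(n))}{\#B(n)}=\|\lambda(\mu_n)\|.$$
Thus $\rho(n)$ is the spectral radius of the Cayley graph with generating set~$B(n)$.
\end{notation}

\begin{definition}
A subset $A\subset\Gamma$ is \emph{exponentially negligible} if $\mu_n(A)\leqslant Ce^{-cn}$ for some $C,c>0$ and all~$n$.
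\end{definition}

If $H$ is an amenable subgroup of~$\Gamma$, then $\ell^2(\Gamma/H)$ is weakly contained in~$\lambda$. Therefore
\begin{equation}\label{E:coset}
\mu_n(gH)\leqslant\rho(n)\qquad\text{for all }g\in\Gamma.
\end{equation}

We recall the hyperbolic spaces on which $\Gamma$ acts. Suppose that $\Gamma\subset\SL_2(K)$, and that $v$ is an absolute value on~$K$ which is either discrete or induced by an embedding $K\to\mathbb C$. Let $X_v$ be the Bruhat--Tits tree in the first case (it need not be locally finite), and $\Hh^3$ in the second. Let $\|\cdot\|_v$ be the sup norm, respectively the Hermitian norm, on~$K^2$, and also the associated operator norm. With the standard base point~$o$ and a suitable edge length,
\begin{equation}\label{E:dist}
d(o,go)=2\log\|g\|_v=2\log\|g^{-1}\|_v .
\end{equation}
The translation length of~$g$ on~$X_v$ is $2\,\big|\log|\theta|_v\big|$, where $\theta$ is an eigenvalue of~$g$, and $g$ is \emph{loxodromic} if this number is positive.

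A \emph{global field} is a finite extension of $\Q$ or of $\F_p(t)$. The \emph{degree} of a subvariety of $\SL_2$ is the sum of the degrees of its components in the affine space of matrices.

\begin{theorem}\label{T:main}
For $\Gamma$ as above, and for every finite symmetric generating set, the following hold.
\begin{itemize}
\item[(a)] There are $C,c>0$ such that $\rho(n)\leqslant Ce^{-cn}$ for all~$n$.
\item[(b)] For every $d$ there are $C_d,c_d>0$ such that $\mu_n(Z)\leqslant C_de^{-c_dn}$ for all~$n$ and all proper subvarieties $Z$ of $\SL_2(\overline\F)$ of degree at most~$d$.
\item[(c)] There are finitely many spaces $X_v$, independent of the generating set, such that the elements which are loxodromic on none of them form an exponentially negligible set.

If the traces of~$\Gamma$ lie in a global field, then there are $C,c>0$ such that all but a proportion $Ce^{-cn}$ of the elements of~$B(n)$ have translation length at least~$cn$ on one of these spaces.
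\end{itemize}
\end{theorem}

\begin{remark}\label{R:PGL}
The theorem applies to subgroups of $\mathrm{PGL}_2(\F)$ as well. Indeed, take the preimage in $\SL_2(\overline\F)$ of the group and of its generating set. For $n\geqslant2$, the ball upstairs is the full preimage of the ball downstairs.
\end{remark}

\begin{openproblems}
Our argument leaves the following questions open.
\begin{enumerate}
\item Do (a) and (b) hold for all finitely generated Zariski dense subgroups of simple algebraic groups, over all fields? The factorization~\eqref{E:plucker} below is special to $2\times2$ matrices.
\item Is the translation length in (c) linear for all fields?
\end{enumerate}
\end{openproblems}

\section{Proofs}

Nearly all the work goes into (a). Supposing that it fails, we find many elements which send one fixed line to another (Sections~\ref{S:norm} and~\ref{S:segments}). We then construct connecting words (Section~\ref{S:connectors}), and obtain more elements than the balls can hold (Section~\ref{S:end}).

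The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on $\Gamma$, on its generators, and on auxiliary choices that have been fixed. The \emph{weight} of a set $A\subset\Gamma$ is
$$W(A)=\sum_{g\in A}e^{-h|g|}.$$

\subsection{The field}

Proper algebraic subgroups of $\SL_2$ are virtually solvable, so $\Gamma$ is Zariski dense. Its span over the field generated by its traces is a quaternion algebra. After a conjugation we may therefore assume that $\Gamma\subset\SL_2(K)$, where $K$ is a finite extension of this trace field. The field $K$ is infinite and finitely generated. We distinguish two cases.

In the \emph{global case}, $K$ is a global field. Let $V$ be a finite non-empty set of places, containing the archimedean ones, outside which all entries of~$\Gamma$ are integral.

In the \emph{non-global case}, choose a transcendence basis $t_1,\dots,t_m$ of $K$ over its prime field consisting of traces. We have $m\geqslant1$, and $m\geqslant2$ in positive characteristic. Then $K$ is a function field in one variable over the subfield $K_0$ generated by $t_2,\dots,t_m$. Let $V$ be a finite non-empty set of places of $K/K_0$ containing all poles of the entries of~$\Gamma$.

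In both cases let $s=\#V$, and let $\OO$ be the ring of elements of~$K$ which are integral outside~$V$. The \emph{size} of a number, vector or matrix $a$ is $\|a\|=\max_{v\in V}\|a\|_v$. Elements of $B(n)$ have size at most $e^{Cn}$. The product formula shows that
\begin{equation}\label{E:liouville}
0\neq a\in\OO,\quad \|a\|\leqslant T\qquad\Longrightarrow\qquad |a|_v\geqslant T^{-C}\ \text{ for all } v\in V.
\end{equation}

We also fix an integrally closed, finitely generated ring $R$ with fraction field~$K$, containing the entries of~$\Gamma$. In the global case we take $R=\OO$. The next lemma is standard; compare~\cite{GTY}.

\begin{lemma}\label{L:finite}
There is a finite set $U$ of absolute values on~$K$, each discrete or archimedean, with the following property. For every~$T$, only finitely many $a\in R$ satisfy $|a|_u\leqslant1$ for the discrete $u\in U$ and $|a|_u\leqslant T$ for the others. In characteristic zero, $U$ contains an archimedean absolute value. In the global case one can take $U=V$.
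\end{lemma}

\begin{proof}
The global case is clear. In general, let $k_0$ be the prime field and $k_1$ its algebraic closure in~$K$. Embed $\operatorname{Spec}(R\otimes k_0)$ as an open subset of a normal projective variety, and put in~$U$ the valuations given by the divisors in the complement. An element of~$R$ which is integral at all of them lies in~$k_1$. In positive characteristic $k_1$ is finite, and we are done.

In characteristic zero there is a homomorphism $R\to\overline\Q$. It is injective on $R\cap k_1$, and its image is integral over $\Z[1/N]$ for some~$N$. We add to~$U$ an archimedean extension to~$K$ of each archimedean place of~$k_1$, and a discrete extension of each place of~$k_1$ dividing~$N$.
\end{proof}

Consider the homomorphism $\theta\mapsto(\log|\theta|_u)_{u\in U}$ on~$R^\times$. By the lemma, the preimage of a cube of side $T\geqslant1$ has at most $CT^{\#U}$ elements. Hence $R^\times$ is finitely generated, and only polynomially many of its elements are eigenvalues of elements of~$B(n)$.

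A \emph{line} is a point of $\mathbb P^1(K)$. For lines $p,q$ we put
$$\Gamma(p,q)=\{g\in\Gamma : gp=q\}.$$
This set is empty or a coset of a solvable subgroup. If an element of~$\Gamma$ fixes a line, its eigenvalues lie in $R^\times\cap\OO^\times$, because both rings are integrally closed. If it fixes two given lines, it is determined by its eigenvalue on the first. So there is $\kappa\geqslant1$ such that for $n\geqslant2$, at most $n^\kappa$ elements of $R^\times$ are eigenvalues of elements of~$B(n)$, and
\begin{equation}\label{E:two}
\#\big(B(n)\cap\Gamma(p,q)\cap\Gamma(p',q')\big)\leqslant n^\kappa\qquad\text{whenever }(p,q)\neq(p',q').
\end{equation}

\subsection{Products without cancellation}

A finite set $F\subset\Gamma$ is \emph{in general position} if any four of its elements are linearly independent in $M_2(K)$. In this case $F^{-1}$ is also in general position, since inversion is linear on~$\SL_2$, and a non-zero linear form vanishes on at most three elements of~$F$. Every Zariski dense subgroup contains arbitrarily large sets in general position.

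\begin{lemma}\label{L:marker}
Let $F$ be in general position. There is $c>0$ such that for any $a,b\in\Gamma$, all but at most $3s$ elements $f\in F$ satisfy
$$\|afb\|_v\geqslant c\,\|a\|_v\|b\|_v\qquad\text{for all }v\in V.$$
\end{lemma}

\begin{proof}
For each $v$, one of the four matrix units $e$ satisfies $\|aeb\|_v\geqslant\frac12\|a\|_v\|b\|_v$. The matrix units are linear combinations of any four elements of~$F$. So, for $c$ small, at most three elements of~$F$ fail at~$v$.
\end{proof}

\begin{lemma}\label{L:close}
Let $a,b,\tilde a,\tilde b\in\Gamma$ satisfy $ab=\tilde a\tilde b=y$, and let $E\geqslant1$. Suppose that for all $v\in V$,
$$\|y\|_v\geqslant e^{-E}\|a\|_v\|b\|_v,\qquad \|y\|_v\geqslant e^{-E}\|\tilde a\|_v\|\tilde b\|_v,\qquad \big|\log\|b\|_v-\log\|\tilde b\|_v\big|\leqslant E.$$
Then $\|a^{-1}\tilde a\|\leqslant e^{CE}$.
\end{lemma}

\begin{proof}
By \eqref{E:dist} and the hyperbolicity of $X_v$, the points $ao$ and $\tilde ao$ lie within $CE$ of the geodesic $[o,yo]$. Their distances from $yo$ differ by at most~$2E$.
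\end{proof}

\begin{lemma}\label{L:rigid}
For every $T$ there is $f_*\in\Gamma$ such that only finitely many $l\in\Gamma$ satisfy both $\|l\|\leqslant T$ and $\|f_*^{-1}lf_*\|\leqslant T$.
\end{lemma}

\begin{proof}
In the global case $f_*=1$ will do. In the non-global case, the matrices over~$\OO$ of size at most~$T$ form a finite-dimensional $K_0$-vector space~$\mathcal L$. Let $\gamma\in\Gamma$ have trace~$t_1$, and let $\tau$ be an eigenvalue of~$\gamma$. Some valuation of $K(\tau)$, trivial on~$K_0$, is non-zero on~$\tau$. It takes finitely many values on any finite-dimensional $K_0$-subspace.

In an eigenbasis, conjugation by $\gamma^N$ multiplies the off-diagonal entries by $\tau^{\pm2N}$. Hence, if $\mathcal L'$ is another finite-dimensional $K_0$-space of matrices and $N$ is large, every $l\in\mathcal L$ with $\gamma^{-N}l\gamma^N\in\mathcal L'$ commutes with~$\gamma$.

Let $\gamma_1$ be a conjugate of~$\gamma$ sharing no eigenvector with it. Apply this observation to $\gamma_1$ and $\mathcal L'=\mathcal L$, obtaining an exponent~$N_1$. Then apply it to $\gamma$ and $\mathcal L'=\gamma_1^{N_1}\mathcal L\gamma_1^{-N_1}$, obtaining~$N$. Put $f_*=\gamma^N\gamma_1^{N_1}$. If $l$ and $f_*^{-1}lf_*$ lie in~$\mathcal L$, then $l$ commutes with~$\gamma$, and therefore also with~$\gamma_1$. Thus $l=\pm1$.
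\end{proof}

\begin{proposition}\label{P:weight}
For $D\geqslant1$, the set of elements of size at most $e^D$ has weight at most $CD^s$.
\end{proposition}

\begin{proof}
Fix $F$ in general position with $\#F>3s$. Let $f_*$ be given by Lemma~\ref{L:rigid}, for a value of $T$ to be specified. Let $A$ be a finite set of elements of size at most~$e^D$. For $z\in\Gamma$ and $x\in A$, use Lemma~\ref{L:marker} to choose first $f'\in F$ and then $f\in F$ such that $y=zff_*f'x$ satisfies, for all $v\in V$,
$$\|f_*f'x\|_v\geqslant c\|f_*\|_v\|x\|_v,\qquad \|y\|_v\geqslant c\|z\|_v\|f_*f'x\|_v .$$
Suppose that $(\tilde z,\tilde x)$ gives the same $y,f,f'$, and that $\log\|\tilde x\|_v$ and $\log\|x\|_v$ have the same integer part for each~$v$. Lemma~\ref{L:close} applies to the factorizations $(zf)(f_*f'x)$ and $(zff_*)(f'x)$ and their counterparts for $(\tilde z,\tilde x)$, with a constant $E$ that does not depend on~$f_*$. It bounds the sizes of $l=(zf)^{-1}\tilde zf$ and of $f_*^{-1}lf_*$. We take this bound for~$T$. Then the map $(z,x)\mapsto y$ is at most $CD^s$-to-one.

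Start with $Y_0=\{1\}$, and let $Y_{j+1}$ be the image of $Y_j\times A$. We get $W(Y_j)\geqslant\big(W(A)/CD^s\big)^j$. On the other hand, $Y_j$ lies in a ball whose radius is linear in~$j$, and $W(B(n))=e^{o(n)}$. So $W(A)\leqslant CD^s$.
\end{proof}

In particular $W(B(n))\leqslant Cn^s$. Increasing $\kappa$, we may assume that
\begin{equation}\label{E:growth}
\#B(n)\leqslant n^\kappa e^{hn}\qquad(n\geqslant2).
\end{equation}

\subsection{Sets of large norm}\label{S:norm}

The following proposition is in the spirit of Haagerup's inequality~\cite{Haagerup}. Its first step is the localization of operator norms of~\cite{CTWY}.

\begin{proposition}\label{P:norm}
There is $C$ such that for all $n\geqslant2$ and $A\subset B(n)$, there are lines $p,q$ with
$$\mu_n\big(A\cap\Gamma(p,q)\big)\geqslant n^{-C}\Big(\frac{\Lambda(A)}{\#B(n)}\Big)^{C}.$$
\end{proposition}

\begin{proof}
Let $\nu$ be the restriction of $\mu_n$ to~$A$, and let $r=\|\lambda(\nu)\|\leqslant1$. We use the space $X=\prod_{u\in U}X_u$ with the sup metric. Elements of $B(n)$ move its base point~$o$ by at most $C_0n$, for some constant~$C_0$.

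\emph{Step 1: localization.} Trees and $\Hh^3$ have finite Nagata dimension, and so do their finite products \cite[Proposition 2.5, Theorem 2.6 and Section 3]{LS}. This means that for every $t>0$, the space $X$ is covered by a bounded number of families of sets of diameter at most $Ct$, distinct sets of one family being at distance at least~$t$. Take $t=3C_0n$, and assign each $x\in\Gamma$ to one set of the cover containing $x^{-1}o$.

Choose a finitely supported $\xi_0\geqslant0$ with $\|\lambda(\nu)\xi_0\|\geqslant\frac r2\|\xi_0\|$, and split it into pieces according to this assignment. Pieces from the same family have images under $\lambda(\nu)$ with disjoint supports. So some piece $\xi\neq0$ satisfies $\|\lambda(\nu)\xi\|\geqslant cr\|\xi\|$. After a right translation, its support contains the identity. Normalizing $\xi$ and $\lambda(\nu)\xi$, we obtain unit vectors $\xi,\eta\geqslant0$, supported on elements $x$ with $d(o,xo)\leqslant Cn$, such that
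$$\sum_g\nu(g)\sum_x\xi(x)\eta(gx)\geqslant cr.$$
The inner sum is at most~$1$. So it is at least $cr$ on a set $A'$ with $\nu(A')\geqslant cr$. For $g\in A'$ put $m_g(x)=\min\big(\xi(x)^2,\eta(gx)^2\big)$. By the Cauchy--Schwarz inequality, the measure $m_g$ has total mass at least~$cr^2$.

\emph{Step 2: centers.} For vertices $y,y'$ of a tree, let $I(y,y')$ be the set of vertices of $[y,y']$. In $\Hh^3$, with hyperbolicity constant~$\delta$, let $I(y,y')$ be the set of $z$ for which the Gromov product $(y\cdot y')_z$ is less than $4\delta$. It lies in a bounded neighbourhood of $[y,y']$.

Take a finitely supported probability measure on the vertices of a tree, or on~$\Hh^3$, and let $z$ be a vertex, respectively a point, minimizing the mean distance. We claim that $z\in I(y,y')$ with probability at least $\frac13$, for independent random $y,y'$. In a tree this holds because each branch at~$z$ has mass at most~$\frac12$. In $\Hh^3$, fix $y'$ with $d(z,y')\geqslant4\delta$, and move $z$ a distance $4\delta$ towards~$y'$. The distance to any $y$ with $(y\cdot y')_z\geqslant4\delta$ drops by at least $2\delta$, and all other distances grow by at most~$4\delta$. So such points $y$ have mass at most~$\frac23$, and the claim follows.

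Fix $M$ with $\#U\cdot(2/3)^M\leqslant\frac12$. Define the \emph{hull} of $x_1,\dots,x_{2M}\in\Gamma$ to be
$$\prod_{u\in U}\ \bigcup_{i=1}^M I(x_{2i-1}o,x_{2i}o)\ \subset X .$$
By the claim, for $g\in A'$ there is a point $z_g\in X$ which lies in the hull with probability at least~$\frac12$, when the $x_i$ are sampled independently from the normalization of~$m_g$. Consequently $z_g$ lies in the hull of a sample from $\xi^2$ with probability at least $cr^{4M}$. The same is true of $gz_g$ and~$\eta^2$.

Partition $\Hh^3$ into the Voronoi cells of a net. In a tree, call the vertices cells, and in $X$ take products of cells. Each of our hulls meets at most $Cn^{\#U}$ cells. So, for each of $\xi^2$ and $\eta^2$, at most $Cn^{\#U}r^{-4M}$ cells meet the hull with probability at least $cr^{4M}$. Hence there are two cells $Q,Q'$ such that
$$A''=\{g\in A : gQ\cap Q'\neq\emptyset\}\qquad\text{satisfies}\qquad\nu(A'')\geqslant n^{-C}r^C.$$

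\emph{Step 3: a common line.} It suffices to cover $A''$ by a bounded number of sets $\Gamma(p,q)$. All elements $g_0^{-1}g$ with $g_0,g\in A''$ fix one and the same vertex in each tree factor.

Suppose that the characteristic is zero. In each factor $\Hh^3$, the elements of $A''$ lie in $b\Omega a^{-1}$, for some $a,b\in\SL_2(\mathbb C)$ and a fixed compact set~$\Omega$. We can therefore split $A''$ into a bounded number of classes such that, for $g_0,g$ in one class, $a^{-1}g_0^{-1}ga$ is as close to the identity as we wish in all these factors. Fix a class and an element $g_0$ of it. By Lemma~\ref{L:finite}, the elements $g_0^{-1}g$, and the products of any two of them, all have trace exactly~$2$. Two unipotent matrices whose product has trace~$2$ fix a common line. So all the $g_0^{-1}g$ fix one line~$p$, and the class lies in $\Gamma(p,g_0p)$.

In positive characteristic all factors are trees. By Lemma~\ref{L:finite}, the elements $g_0^{-1}g$ lie in a subgroup $\Sigma$ whose traces belong to a fixed finite set. If $\Sigma$ spans $M_2(K)$, its elements are determined by four traces, so its order is bounded. Otherwise $\Sigma$ is triangularizable over $\overline K$, and its diagonal entries lie in a fixed finite set. In both cases $\Sigma$ has a unipotent subgroup of bounded index, and this subgroup fixes a line.
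\end{proof}

\subsection{Many elements in one coset}\label{S:segments}

The norm is monotone on non-negative functions, so $\Lambda(B(n+m))\leqslant\Lambda(B(n))\Lambda(B(m))$. If $\Lambda(B(n))<e^{hn}$ for a single~$n$, then Theorem~\ref{T:main}(a) follows. From now on we suppose, for a contradiction, that
\begin{equation}\label{E:absurd}
\Lambda(B(n))\geqslant e^{hn}\qquad\text{for all }n.
\end{equation}
We call a pair of lines $(p,q)$ \emph{$E$-heavy at scale~$n$} if $\#(B(n)\cap\Gamma(p,q))\geqslant n^{-E}e^{hn}$. An element of $B(n)$ is \emph{$E$-light} if it lies in $\Gamma(p,q)$ for no such pair.

\begin{lemma}\label{L:heavy}
\begin{itemize}
\item[(i)] There is $E_0$ such that an $E_0$-heavy pair exists at every scale $n\geqslant2$.
\item[(ii)] For every $E'$ there is $E$ such that, for $n\geqslant2$, the set $A$ of $E$-light elements of $B(n)$ satisfies $\Lambda(A)\leqslant n^{-E'}e^{hn}$.
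\item[(iii)] For $n$ large in terms of~$E$, there are at most $n^{E+\kappa+1}$ pairs which are $E$-heavy at scale~$n$. Their lines are spanned by vectors of $\OO^2$ of size at most $e^{Cn}$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Proposition~\ref{P:norm} and \eqref{E:growth}, together with \eqref{E:absurd} for~(i). By \eqref{E:two}, $M$ heavy pairs account for at least $Mn^{-E}e^{hn}-M^2n^\kappa$ elements of~$B(n)$. For $M=\lceil2n^{E+\kappa}\rceil$ and $n$ large this contradicts~\eqref{E:growth}.

If $(p,q)$ is heavy, choose $g,g'\in B(n)\cap\Gamma(p,q)$ with $g'\neq\pm g$. Let $\theta\in\OO$ be the eigenvalue of $g^{-1}g'$ on~$p$. A non-zero column of the adjugate of $g^{-1}g'-\theta$ spans~$p$, and its image under $g$ spans~$q$.
\end{proof}

Part (i) loses an uncontrolled power of~$n$. The next proposition removes most of this loss, by cutting long elements into shorter ones.

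\begin{proposition}\label{P:segments}
For every large integer $L$ there are lines $p,q$, spanned by vectors of $\OO^2$ of size at most~$L^{C}$, a number $D\geqslant L^{1/(2s)}$, and a set $A\subset B(2L)\cap\Gamma(p,q)$, such that
$$W(A)\geqslant L^{1/2}\qquad\text{and}\qquad e^D\leqslant\|x\|\leqslant e^{2D}\ \text{ for all }x\in A.$$
\end{proposition}

\begin{proof}
Put $\epsilon=1/(100\kappa)$ and $E_1=E_0+\kappa+2$. Let $E$ be given by Lemma~\ref{L:heavy}(ii) for $E'=(\kappa+1)/\epsilon$. Put
$$k=\big\lceil 3h^{-1}(E_0+2E_1+4\kappa+3)\log L\big\rceil,\qquad J=L^2,\qquad N=kJ\leqslant L^3 .$$
Choose $(p_0,q_0)$ which is $E_0$-heavy at scale~$N$, and let $G=B(N)\cap\Gamma(p_0,q_0)$. For each $g\in G$ fix a factorization $g=g_J\cdots g_1$ with $g_j\in B(k)$, and put $p_j=g_j\cdots g_1p_0$. Let $P$ be the set of lines occurring in pairs which are $E$-heavy at scale~$k$. It has at most $k^C$ elements, and they are spanned by vectors of $\OO^2$ of size at most~$L^C$.

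\smallskip
{\bf Claim A} \ For at least half of the elements $g\in G$, we have $p_j\in P$ for all but at most $\epsilon J$ indices $j\in[1,J]$.

We discard three sets, each of cardinality $o(N^{-E_0}e^{hN})$.

First, let $P_j$ be the set of lines $r$ with $\#(B(jk)\cap\Gamma(p_0,r))\geqslant N^{-E_1}e^{hjk}$. By \eqref{E:growth}, $\#P_j\leqslant N^{E_1+\kappa}$. The product $g_J\cdots g_{j+1}$ determines~$p_j$. So at most $N^{\kappa-E_1}e^{hN}$ elements of~$G$ have $p_j\notin P_j$. We discard these, for all~$j$.

Second, suppose that $g_j\in\Gamma(p',q')$ for a pair $(p',q')\neq(p_{j-1},p_j)$ which is $E$-heavy at scale~$k$. Since $p_{j-1}\in P_{j-1}$ and $p_j\in P_j$, the bound \eqref{E:two} and Lemma~\ref{L:heavy}(iii) leave at most $N^{2E_1+2\kappa+1}$ possibilities for~$g_j$. There are at most $N^{2\kappa}e^{h(N-k)}$ possibilities for the two products $g_J\cdots g_{j+1}$ and $g_{j-1}\cdots g_1$. Summing over~$j$, and using the choice of~$k$, we discard at most $N^{-E_0-1}e^{hN}$ elements.

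Third, let $\pi$ be the representation of $\Gamma$ on $\ell^2(\mathbb P^1(K))$. Stabilizers are solvable, so $\pi$ is weakly contained in~$\lambda$. For sets $A_j\subset B(k)$, the number of sequences $g_j\in A_j$ with $g_J\cdots g_1p_0=q_0$ is a matrix entry of $\pi(1_{A_J})\cdots\pi(1_{A_1})$. Hence it is at most $\prod_j\Lambda(A_j)$. The number of $g\in G$ with at least $\epsilon J$ factors that are $E$-light is therefore at most
$$2^J\,(k^\kappa e^{hk})^J\,k^{-E'\epsilon J}=(2/k)^Je^{hN}.$$
We discard these too.

For the remaining elements, $(p_{j-1},p_j)$ is $E$-heavy at scale~$k$ whenever $g_j$ is not light. This proves Claim~A.

\smallskip
{\bf Claim B} \ Let $m\in[L,2L]$ be a multiple of~$k$, and let $T_m$ be the set of $x\in B(m)$ which send some line of~$P$ to a line of~$P$. Then $\#T_m\geqslant L^{-1/4}e^{hm}$.

Suppose not, and write $m=ik$. For $g$ as in Claim~A, some residue class modulo~$i$ contains at most $\epsilon J/i$ indices $j\in[1,J]$ with $p_j\notin P$. Cut the factorization of~$g$ at the indices of this class. We obtain two end pieces of length at most~$m$, and $b\geqslant J/i-2\geqslant L/3$ blocks belonging to $B(m)$. At most $2\epsilon J/i\leqslant3\epsilon b$ of the blocks lie outside~$T_m$. For a given residue class, the number of such $g$ is thus at most
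$$e^{hN}\,(2L)^{2\kappa}\;2^b\,(2L)^{3\epsilon\kappa b}\,L^{-(1-3\epsilon)b/4}\ \leqslant\ e^{hN}(2L)^{2\kappa}L^{-b/5}.$$
The sum over the $i$ classes is far smaller than $\frac12N^{-E_0}e^{hN}$. This contradiction proves Claim~B.

\smallskip
By Claim~B, $\sum_me^{-hm}\#T_m\geqslant L^{3/4}/(2k)$. An element $x$ contributes at most $Ce^{-h|x|}$ to this sum. So $W(\bigcup_mT_m)\geqslant cL^{3/4}/k$. By Proposition~\ref{P:weight}, the elements of size at most $\exp(L^{1/(2s)})$ have weight at most $CL^{1/2}$, and we remove them. We sort the others by a pair $(p,q)\in P^2$ with $xp=q$, and by the dyadic interval containing $\log\|x\|$. There are at most $(\log L)^C$ classes, and the one of largest weight is the required set~$A$.
\end{proof}

\subsection{Connecting words}\label{S:connectors}

A product $x_1wx_2$, with $x_1,x_2$ fixing a line~$p$, can be rewritten as $(x_1l)\,w\,(w^{-1}l^{-1}wx_2)$ for any $l$ fixing both $p$ and~$wp$. The number of relevant elements $l$ may be a large power of~$L$, which would outweigh the factor $L^{1/2}$ of Proposition~\ref{P:segments}. The following proposition eliminates this ambiguity.

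\begin{proposition}\label{P:connectors}
Fix $C_1$, and let $L$ be large. Let $p$ be a line spanned by a vector of $\OO^2$ of size at most $L^{C_1}$. There is a finite family $(w_\omega)_{\omega\in\Omega}$ of elements of length at most $C\log L$ with the following properties.
\begin{itemize}
\item[(i)] For all $a,b\in\Gamma$, we have $\sum e^{-h|w_\omega|}\geqslant L^{-1/5}$, where the sum is over those $\omega$ for which
$$\|aw_\omega b\|_v\geqslant L^{-C}\|a\|_v\|b\|_v\qquad\text{for all }v\in V.$$
\item[(ii)] For any $\gamma\in\Gamma$ and any lines $r,r'$, at most $L^{1/5}$ pairs $(z,\omega)\in\gamma B(3L)\times\Omega$ satisfy $zp=r$ and $zw_\omega p=r'$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof in the global case]
We write $[y,y']$ for the determinant of two vectors, and we also denote by~$p$ the given vector.

\emph{Good primes.} Put $\beta=\kappa+2$. Call a prime ideal $\pp$ of~$\OO$ \emph{good} if
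\begin{itemize}
\item its norm satisfies $L^\beta<N\pp\leqslant L^{2\beta}$,
\item the vector $p$ is non-zero modulo~$\pp$, and
\item $\theta^2\not\equiv1\pmod\pp$ for every unit $\theta\neq\pm1$ which is an eigenvalue of an element of $B(6L)$.
\end{itemize}
There are at most $(6L)^\kappa$ such units, and each $\theta^2-1$ has $O(L)$ prime factors. So the last two conditions exclude only $O(L^{\kappa+1})$ primes. By Mertens' theorem for global fields,
\begin{equation}\label{E:mertens}
\sum_{\pp\text{ good}}\frac1{N\pp+1}=\log2+o(1).
\end{equation}

\emph{The family.} Put $k=\lceil4\beta h^{-1}\log L\rceil$. Let $\mathcal C=B(k)\cap\Gamma(p_0,q_0)$, for a pair which is $E_0$-heavy at scale~$k$. Represent $p_0$ by a vector of $\OO^2$ of size at most~$L^C$, and $q_0$ by the image of this vector under a fixed element of~$\mathcal C$. Then $xp_0=\theta(x)q_0$ for $x\in\mathcal C$, where the unit $\theta(x)$ takes at most $(2k)^\kappa$ values.

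Let $F$ be a set in general position, whose cardinality will be fixed below. Let $F'=\{f\in F:[fp,p_0]\neq0\}$, so that $\#F'\geqslant\#F-3$. By \eqref{E:two}, for $f\in F'$ and any line~$r$,
\begin{equation}\label{E:noatom}
\#\{x\in\mathcal C: xfp\in r\}\leqslant k^\kappa\leqslant L^{-3\beta}\,\#\mathcal C.
\end{equation}
Choose $\omega=(g,x,f,g',x',f')$ uniformly at random in $(F\times\mathcal C\times F')^2$, and put
$$w_\omega=(gxf)^{-1}\,g'x'f',\qquad \Delta(\omega)=[p,w_\omega p]=[gxfp,\ g'x'f'p].$$

Let $\pp$ be good. The two vectors in the last bracket define independent, identically distributed points of the projective line over $\OO/\pp$. By the Cauchy--Schwarz inequality these points coincide with probability at least $1/(N\pp+1)$, and in that event $\pp$ divides $\Delta(\omega)$.

There are $O(L^{2\beta})$ good primes, and by \eqref{E:noatom} we have $\Delta(\omega)=0$ with probability at most $L^{-3\beta}$. So \eqref{E:mertens} shows that the number of good primes dividing $\Delta(\omega)$, counted as zero if $\Delta(\omega)=0$, has expectation at least~$\frac12$. On the other hand, $\Delta(\omega)$ has size at most~$L^C$, where $C$ does not depend on~$F$ once $L$ is large. The number of good primes dividing it is therefore bounded. We conclude that, with probability at least some $c_0>0$ \emph{independent of~$F$},
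\begin{equation}\label{E:goodomega}
\Delta(\omega)\text{ is non-zero and divisible by a good prime.}
\end{equation}

Now fix $F$ so large that $(3s+3)/(\#F-3)\leqslant c_0/4$. Put
$$u=g^{-1}g',\qquad y=xfp,\qquad y'=x'f'p .$$
Let $\Omega$ be the set of $\omega$ satisfying \eqref{E:goodomega} for which $[q_0,uq_0]$, $[y,uq_0]$ and $[uy',q_0]$ are all non-zero. The first of these vanishes with probability at most $3/\#F$. By \eqref{E:noatom}, each of the other two vanishes with probability at most~$L^{-3\beta}$.

\emph{Proof of (i).} The word $w_\omega$ begins with $f^{-1}$, and the rest of it has size at most~$L^C$. Apply Lemma~\ref{L:marker} to~$F^{-1}$, with the other five coordinates of~$\omega$ fixed. It shows that the inequalities in (i) fail with probability at most $3s/\#F'$. So a proportion at least $c_0/2$ of all sextuples lie in~$\Omega$ and satisfy them. Since $\#\mathcal C\geqslant k^{-E_0}e^{hk}$ and $|w_\omega|\leqslant2k+C$, the sum in (i) is at least $ck^{-2E_0}\geqslant L^{-1/5}$.

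\emph{Proof of (ii).} Let $(z,\omega)$ and $(\tilde z,\tilde\omega)$ be two solutions, and let $l=z^{-1}\tilde z$. Both $l$ and $w_\omega^{-1}lw_{\tilde\omega}$ fix the line~$p$, and their eigenvalues are units. So $\Delta(\tilde\omega)=[lp,lw_{\tilde\omega}p]$ is a unit times $\Delta(\omega)$. By \eqref{E:liouville} this unit has size at most~$L^C$. By the unit theorem, $\Delta$ takes at most $(\log L)^C$ values on the set of solutions.

Next we show that the value of $\Delta(\omega)$ leaves $L^{o(1)}$ possibilities for $\omega\in\Omega$. We may fix $g,g',f,f',\theta(x)$ and $\theta(x')$. This determines $[y,q_0]=\theta(x)^{-1}[fp,p_0]$, and likewise $[y',q_0]$. Since $\Delta(\omega)=[y,uy']$, the Pl\"ucker relation gives
\begin{equation}\label{E:plucker}
[y,uq_0]\cdot[uy',q_0]=[y,q_0]\,[y',q_0]-\Delta(\omega)\,[q_0,uq_0].
\end{equation}
The right side is known, and the two factors on the left are non-zero elements of~$\OO$ of size at most~$L^C$. By the divisor bound, their product has $L^{o(1)}$ ideal divisors. Each of these has at most $(\log L)^C$ generators of size at most~$L^C$. So there are $L^{o(1)}$ possibilities for the two factors. As $q_0,uq_0$ is a basis of~$K^2$, the factors determine $y$ and~$y'$. Finally, $x$ is determined by its values on the basis $p_0,fp$, and similarly for~$x'$.

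It remains to bound the number of $z$ for a given~$\omega$. Two of them differ by an element $l\in B(6L)$ fixing the distinct lines spanned by $p$ and $w_\omega p$. Let $\theta$ and $\theta^{-1}$ be the corresponding eigenvalues. Modulo a good prime dividing $\Delta(\omega)$, these two vectors are non-zero and proportional, so $\theta^2\equiv1$. By the definition of good primes $\theta=\pm1$, and thus $l=\pm1$.
\end{proof}

In the non-global case, infinite residue fields play the role of the good primes.

\begin{lemma}\label{L:special}
In the non-global case there are finitely many homomorphisms $\phi_i$ from $R$ to fields, such that the group $\{\theta\in R^\times:\phi_i(\theta)=1\text{ for all }i\}$ is finite, and the group $\Gamma_0=\{g\in\Gamma:\phi_i(g)=1\text{ for all }i\}$ is Zariski dense.
\end{lemma}

\begin{proof}
A non-central normal subgroup of~$\Gamma$ is Zariski dense. The intersection of two such subgroups contains their commutator, so it is again non-central. Since $R^\times$ is finitely generated, it is enough to prove the following: given $\theta\in R^\times$ of infinite order, there is $\phi$ which kills a non-central element of~$\Gamma$, and for which $\phi(\theta)$ has infinite order.

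We first find $\gamma\in\Gamma$ with a transcendental eigenvalue~$\tau$, such that $\theta$ and $\tau$ are algebraically independent in positive characteristic, and multiplicatively independent in characteristic zero. In positive characteristic this is possible because $\theta$ is transcendental and the trace field has transcendence degree at least~$2$.

In characteristic zero, start with any $\gamma$ having a transcendental eigenvalue~$\tau$, and suppose that $\theta$ and $\tau$ are multiplicatively dependent. Let $\ord$ be a discrete valuation of $K'=K(\tau)$, trivial on~$\Q$, with $\ord\tau<0$. Take $g\in\Gamma$ whose four entries in an eigenbasis of~$\gamma$ are non-zero. Its diagonal entries $a,d$ satisfy $ad\neq1$. For large~$n$, the trace $a\tau^n+d\tau^{-n}$ of $\gamma^ng$ has negative valuation, so the eigenvalues $\tau_n^{\pm1}$ are transcendental.

Suppose that $\tau_n$ and $\tau$ are multiplicatively dependent for infinitely many~$n$. For these~$n$ we have $\tau_n\in K'$: otherwise $\tau_n$ would be conjugate to $\tau_n^{-1}$ over~$K'$, and hence a root of unity. Choosing $\ord\tau_n<0$, we get $\tau_n\tau^{-n}\to a$ in the valuation topology. These elements lie in the group of elements of~$K'$ with a non-zero power in $\langle\tau\rangle$. On this group $\ord$ has finite kernel, since $K'$ contains only finitely many roots of unity. So they take finitely many values, and eventually $\tau_n=a\tau^n$. This forces $ad=1$, a contradiction. We may therefore replace $\gamma$ by some $\gamma^ng$.

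Now consider the morphism $(\theta,\tau)$ from the affine variety defined by $R[\tau^{\pm1}]$ to $\mathbb G_m^2$, over the prime field. Its image contains a dense open subset of its closure. We claim that the image contains a point at which $\tau$ is a root of unity $\zeta\neq\pm1$ and $\theta$ has infinite order.

If the closure is $\mathbb G_m^2$, take a generic point of the curve $\tau=\zeta$, for a suitable~$\zeta$. Otherwise the characteristic is zero and the closure is a curve on which $\tau$ is non-constant. So $\tau$ is a root of unity at infinitely many points of the image. By the theorem of Ihara, Serre and Tate~\cite{Lang}, an irreducible curve in $\mathbb G_m^2$ with infinitely many torsion points is a torsion translate of a subtorus. This is excluded by the multiplicative independence of $\theta$ and~$\tau$, and the claim follows.

Let $\phi$ be evaluation at a preimage of this point. The matrix $\phi(\gamma)$ has the distinct eigenvalues $\zeta^{\pm1}$, so it has finite order. Thus $\phi$ kills a non-central power of~$\gamma$.
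\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:connectors} in the non-global case]
Fix a set $F\subset\Gamma_0$ in general position with $\#F>3s+3$. The family consists of those $w\in F$ with $wp\neq p$, which excludes at most three elements. Property (i) follows from Lemma~\ref{L:marker}.

For (ii), two solutions with the same $w$ differ by an element $l$ which fixes $p$ and~$wp$, with eigenvalues $\theta$ and~$\theta^{-1}$. Then $lw^{-1}lw$ has eigenvalue~$1$ on~$p$, so its trace is~$2$. Since $\phi_i(w)=1$, we get $\phi_i(\theta^2+\theta^{-2})=\phi_i(\tr l^2)=2$. Hence $\phi_i(\theta^2)=1$ for all~$i$. This leaves a bounded number of possibilities for~$\theta$, and so for~$l$.
\end{proof}

\subsection{Proof of the theorem}\label{S:end}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
We still assume \eqref{E:absurd}. Let $L$ be large, and let $p,q,D,A$ be given by Proposition~\ref{P:segments}. Put $(p_j,A_j)=(p,A)$ for odd~$j$, and $(p_j,A_j)=(q,A^{-1})$ for even~$j$. The elements of $A_j$ send $p_j$ to~$p_{j+1}$. Let $\Omega_j$ be the family given by Proposition~\ref{P:connectors} for the line~$p_j$.

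We define $Y_1=A_1$. Inductively, $Y_{j+1}$ is the set of products
\begin{equation}\label{E:chain}
y=z\,w_\omega\,x\qquad(z\in Y_j,\ \omega\in\Omega_j,\ x\in A_{j+1})
\end{equation}
for which $\|y\|_v\geqslant L^{-C}\|z\|_v\|x\|_v$ for all $v\in V$, with the constant of Proposition~\ref{P:connectors}(i). The connecting words have size at most~$L^C$. So for each $z\in Y_j$ we can fix a factorization
$$z=z_0x_0,\qquad x_0\in A_j,\qquad \|z\|_v\geqslant L^{-C}\|z_0\|_v\|x_0\|_v\quad(v\in V),$$
where $C$ does not depend on~$j$.

\smallskip
{\bf Claim} \ A given $y\in Y_{j+1}$ arises from at most $CL^{1/5}$ such triples $(z,\omega,x)$.

Let $\epsilon>0$ be a small constant. Sort the triples according to the integer parts of $\log\|x\|_v/(\epsilon D)$ and $\log\|x_0\|_v/(\epsilon D)$, for $v\in V$. There are at most $(1+2/\epsilon)^{2s}$ classes. Fix a triple $(z,\omega,x)$, and let $(\tilde z,\tilde\omega,\tilde x)$ range over its class.

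We have $\|y\|_v\geqslant L^{-C}\|z_0\|_v\|x_0\|_v\|x\|_v$. So the norms $\|w_\omega x\|_v$ and $\|x_0w_\omega x\|_v$ agree with $\|x\|_v$ and $\|x_0\|_v\|x\|_v$ up to factors~$L^C$. Since $\log L=o(D)$, Lemma~\ref{L:close} applies with $E=3\epsilon D$ to the factorizations $y=z\cdot(w_\omega x)$ and $y=z_0\cdot(x_0w_\omega x)$. It shows that $l=z^{-1}\tilde z$ and $l_0=z_0^{-1}\tilde z_0$ have size at most $e^{C\epsilon D}$. Moreover $x_0l=l_0\tilde x_0$. Hence $x_0$ sends the line $lp_j$ to the line $l_0p_{j+1}$, and both lines are spanned by vectors of $\OO^2$ of size at most $e^{C\epsilon D}$.

Suppose that $lp_j$ takes three different values. A projective map is determined by the images of three lines, and is given by a matrix whose entries are fixed integer polynomials in the coordinates of the six vectors. So $x_0$ is proportional to an invertible matrix $M$ with entries in~$\OO$, of size at most $e^{C\epsilon D}$. By \eqref{E:liouville},
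$$\|x_0\|_v=\|M\|_v\,|\det M|_v^{-1/2}\leqslant e^{C\epsilon D}\qquad(v\in V),$$
with $C$ independent of~$\epsilon$. For $\epsilon<1/C$ this contradicts $\|x_0\|\geqslant e^D$.

Thus $\tilde zp_j=zlp_j$ takes at most two values on each class. We also have $\tilde zw_{\tilde\omega}p_j=yp_{j+1}$ and $\tilde z\in yB(3L)$. By Proposition~\ref{P:connectors}(ii), each class contains at most $2L^{1/5}$ pairs $(\tilde z,\tilde\omega)$, and each pair determines~$\tilde x$. The claim is proved.

\smallskip
In \eqref{E:chain} we have $|y|\leqslant|z|+|w_\omega|+|x|$. The claim and Proposition~\ref{P:connectors}(i) therefore give
$$W(Y_{j+1})\ \geqslant\ \frac{W(Y_j)\cdot L^{-1/5}\cdot L^{1/2}}{CL^{1/5}}\ \geqslant\ 2\,W(Y_j),$$
once $L$ is large enough. Fix such an~$L$. Then $W(Y_j)$ grows exponentially in~$j$. But $Y_j\subset B(3Lj)$, so $W(Y_j)\leqslant C(Lj)^s$ by Proposition~\ref{P:weight}. This contradiction shows that \eqref{E:absurd} is false, and (a) follows.
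\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
We use the usual induction on dimension. Let $\epsilon_j(n,d)$ be the supremum of $\mu_n(Z)$ over subvarieties $Z$ of dimension at most~$j$ and degree at most~$d$. Clearly $\epsilon_0(n,d)\leqslant de^{-hn}$.

Let $Z$ be irreducible, of dimension $j\in\{1,2\}$ and degree at most~$d$. Its stabilizer $H=\{g:Zg=Z\}$ is a proper algebraic subgroup, hence virtually solvable. Put $m=\lceil n/2\rceil$, let $g_1,g_2,g_3$ be independent with law~$\mu_m$, and let $\alpha$ be the probability that $g_1g_2\in Z$. By the Cauchy--Schwarz inequality, $\alpha^2$ is at most the probability that $g_1\in Zg_2^{-1}\cap Zg_3^{-1}$. Unless $g_3\in g_2H$, this intersection has dimension less than~$j$ and degree at most~$d^2$. By \eqref{E:coset},
$$\alpha^2\leqslant\rho(m)+\epsilon_{j-1}(m,d^2).$$
Every element of $B(n)$ is a product of two elements of~$B(m)$. So \eqref{E:growth} gives $\mu_n(Z)\leqslant Cn^{2\kappa}\alpha$. Together with~(a), this completes the induction.
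\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(c)]
We take the spaces $X_u$ with $u\in U$. If $g$ is loxodromic on none of them, then $|\tr g|_u\leqslant1$ for discrete~$u$, and $|\tr g|_u\leqslant2$ for archimedean~$u$. By Lemma~\ref{L:finite}, $\tr g$ belongs to a fixed finite set. Each level set of the trace is a proper subvariety of degree at most~$2$, so (b) applies.

In the global case $U=V$. If all translation lengths of~$g$ are less than $\epsilon n$, then $\tr g$ is an element of~$\OO$ of size at most $2e^{\epsilon n}$. There are at most $Ce^{C\epsilon n}$ such elements. By (b), the corresponding $g$ have measure at most $Ce^{(C\epsilon-c_2)n}$, which is exponentially small when $\epsilon$ is small.
\end{proof}

\section{Examples}\label{S:examples}

We look at arithmetic groups, at lattices in products of two trees, at pairs of elements, and at measure preserving actions.

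\subsection{Arithmetic groups acting on products of hyperbolic spaces}

Let $K$ be a global field, and let $\OO$ be its ring of $V$-integers, where $V$ contains the archimedean places and $2\leqslant\#V<\infty$. The group $\Gamma=\SL_2(\OO)$ is finitely generated, and it is an irreducible lattice in a group of rank~$\#V$. Examples are the Hilbert modular groups, $\SL_2(\Z[1/N])$ for $N\geqslant2$, and $\SL_2(\F_q[t,t^{-1}])$. By the normal subgroup theorem, $\Gamma$ is not acylindrically hyperbolic. Its triangular subgroup is solvable of exponential growth, so $\Gamma$ does not have property~RD either.

\begin{proposition}
Fix any finite symmetric generating set of $\SL_2(\OO)$. There are $C,c>0$ such that all but a proportion $Ce^{-cn}$ of the elements of $B(n)$ fix no point of $\mathbb P^1(K)$, and have translation length at least~$cn$ on~$X_v$ for some $v\in V$.
\end{proposition}

\begin{proof}
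The second property is Theorem~\ref{T:main}(c). An element of~$B(n)$ which fixes a line has its eigenvalues in~$\OO^\times$, so its trace takes one of at most $n^\kappa$ values. We conclude by Theorem~\ref{T:main}(b).
\end{proof}

\subsection{Lattices in products of two trees}

One cannot replace the finite list of spaces in Theorem~\ref{T:main}(c) by a prescribed member on which the action is non-elementary. Let $p<q$ be primes congruent to~$1$ modulo~$4$. The integer quaternions of norm $p$ or~$q$ which are congruent to~$1$ modulo~$2$ generate a subgroup of $\mathrm{PGL}_2(\Q(i))$. It acts simply transitively on the vertices of the product of the regular trees of valences $p+1$ and $q+1$, and the generators move the base vertex to its neighbours~\cite{Mozes}.

The word length is thus the sum of the two displacements. The ball $B(n)$ has at most $Cq^n$ elements, and at least $q^n$ of them fix the base vertex of the first tree. So a positive proportion of the ball is elliptic on that tree. By Remark~\ref{R:PGL}, Theorem~\ref{T:main} nevertheless applies to this group.

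\subsection{Pairs of elements}

\begin{proposition}
Let $g_1,g_2$ be independent with law~$\mu_n$, and let $w$ be a non-trivial reduced word in two letters. Outside an event of exponentially small probability, $w(g_1,g_2)\neq1$ and the group $\langle g_1,g_2\rangle$ is Zariski dense in~$\SL_2$.
\end{proposition}

\begin{proof}
Since $\Gamma$ contains a non-abelian free group, the equation $w=1$ defines a proper subvariety of $\SL_2\times\SL_2$. For $g_1$ outside a fixed proper subvariety, the fibre over~$g_1$ is a proper subvariety of bounded degree. Two applications of Theorem~\ref{T:main}(b) give the first assertion.

By Theorem~\ref{T:main}(c), we may assume that $g_1$ has infinite order. An infinite proper algebraic subgroup of $\SL_2$ lies in a Borel subgroup or in the normalizer of a torus, so it is metabelian. It remains to apply the first assertion to a non-trivial word in the second derived subgroup of the free group.
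\end{proof}

\subsection{Averages over balls in measure preserving actions}

The convergence of averages over the balls of a word metric is part of the ball averaging problem surveyed in~\cite{Nevo}.

\begin{proposition}
Suppose that $\Gamma$ acts on a probability space $(Y,m)$ preserving the measure, and that the representation on the functions of mean zero in $L^2(Y)$ is weakly contained in~$\lambda$. For every finite symmetric generating set there is $c>0$ such that, for all $f\in L^2(Y)$ and almost all $y\in Y$,
$$\frac1{\#B(n)}\sum_{g\in B(n)}f(gy)=\int f\,dm+o(e^{-cn}).$$
\end{proposition}

\begin{proof}
The error term has $L^2$-norm at most $\rho(n)\|f\|_2$. By Theorem~\ref{T:main}(a), the series $\sum_ne^{2cn}\rho(n)^2$ converges for small~$c$. So the squared errors, multiplied by $e^{2cn}$, have a finite sum almost everywhere.
\end{proof}

The hypothesis holds for Bernoulli shifts. It also holds for the linear action of a Hilbert modular group $\SL_2(\OO_K)$ on the torus $(K\otimes\mathbb R)^2/\OO_K^2$, since the stabilizers of non-trivial characters are unipotent.

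\end{document}
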